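# Non-diagonal open spin-1/2 XXZ quantum chains at the Euler scale: a proof of generalized hydrodynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the spin-1/2 XXZ chain of length $N$ with anisotropy $\Delta\ge1$, the isotropic chain included, and with arbitrary boundary fields. We prove that on space and time scales of order $N$ the unitary evolution of the energy, and of all local and quasi-local charges generated by the fused monodromy matrices, obeys the equations of generalized hydrodynamics. The boundaries act by specular reflection, whatever the fields. The only assumption is a law of large numbers for the charges at time zero. Local equilibrium, ergodicity and the string hypothesis are not assumed. The proof constructs creation operators of Bethe strings on a finite interval and identifies their phase-space distribution, in operator norm, with a function of the macroscopic charge profile.

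## 1 Introduction

The spin-1/2 XXZ chain remains integrable when arbitrary magnetic fields act on its two end spins [21]. For a large class of non-diagonal fields, Niccoli [1] obtained the complete spectrum by separation of variables, together with determinant formulae for some matrix elements. That work was intended as a step toward exact dynamical quantities, and non-equilibrium systems were among its motivations. The method has since been extended to general boundaries [2], and matrix elements remain under study [3, 4]. For the bulk ground state there are form factor series for time-dependent correlations [5]. A state of extensive excitation energy, however, involves exponentially many eigenvectors, and its evolution is much harder to control by such sums.

The accepted large-scale description is generalized hydrodynamics (GHD). It was proposed by Castro-Alvaredo, Doyon and Yoshimura [6] and by Bertini, Collura, De Nardis and Fagotti [7], and was worked out for $\Delta>1$ in [8]. Its derivation assumes relaxation to local generalized Gibbs states. The formula for the currents has been obtained in Bethe eigenstates [9], and a semiclassical derivation from Bethe wave packets was given in [10]. Rigorous results exist for classical systems: hard rods [11], the box-ball system [12] and soliton velocities in the Toda lattice [13]. We know of no earlier derivation of the GHD equations from the unitary dynamics of an interacting quantum chain.

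Theorem 3.2 gives such a derivation for $\Delta\ge1$. It holds for the open chain with the most general boundary fields, at all macroscopic times.

Several ingredients are borrowed. Our charges are open-interval versions of the quasi-local charges of Ilievski, Medenjak and Prosen [14]. Their relation to string densities is the string–charge duality of [15]. The integrated form of GHD that we use is due to Doyon, Spohn and Yoshimura [16] and to Hübner and Doyon [17]. Following a Wigner function in time is standard for free fermions [18].

The new ingredients are Propositions 4.1 and 5.3. The first turns string–charge duality into a pair of operator identities with positivity. The second expresses the Wigner function of the interacting string operators through the macroscopic profile, in every state. This replaces the assumption of local equilibrium.

## 2 Fused monodromy matrices and the open spin-1/2 XXZ chain

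### 2.1 Hamiltonian, R-matrices and boundary matrices

Let $\Delta=\cosh\eta$ with $\eta\ge0$, and let $\mathbf b_\pm\in\mathbb R^3$. The Hamiltonian is

$$\mathsf H_N=\sum_{n=1}^{N-1}\big(\sigma^x_n\sigma^x_{n+1}+\sigma^y_n\sigma^y_{n+1}+\Delta\,\sigma^z_n\sigma^z_{n+1}\big)+\mathbf b_-\!\cdot\boldsymbol\sigma_1+\mathbf b_+\!\cdot\boldsymbol\sigma_N .\tag{2.1}$$

Put $[\lambda]=\eta^{-1}\sin\eta\lambda$ and $c=2\eta^{-1}\sinh\eta$, understood as limits at $\eta=0$. Define $a_0=0$ and

$$a_s(\lambda)=-i\,\partial_\lambda\log\frac{[\lambda-is/2]}{[\lambda+is/2]}\quad(s\ge1),\qquad \mathsf g(u)=\frac1{2\cosh\pi u}.$$

For $\eta=0$ we have $a_s(u)=s/(u^2+s^2/4)$. For $\eta>0$, $a_s$ is the periodization of this function with period $\pi/\eta$. Thus $a_s$ is even and positive on $\mathbb R$, and $a_s,a_s'$ are bounded uniformly in $s$. Fourier transformation gives

$$a_s-\mathsf g*(a_{s-1}+a_{s+1})=\delta_{s1}a_*,\qquad \textstyle\int\mathsf g=\frac12,\qquad |a_*'|\le\pi a_* ,\tag{2.2}$$

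where $a_*$ is $2\pi\mathsf g$ or its periodization. We write $f^\pm(u)=f(u\pm i/2)$. If $f$ is bounded and holomorphic on the strip $|\mathrm{Im}\,\lambda|\le\frac12$, Poisson's formula reads

$$f=\mathsf g*(f^++f^-).\tag{2.3}$$

Let $V_s$ be the unitary irreducible representation of dimension $s+1$ of $U_q(sl_2)$, $q=e^\eta$, or of $su(2)$ if $\eta=0$. Its top vector is denoted $\uparrow$, and $V_1$ is the space of one spin. Let $\Omega_s\in V_s\otimes V_s$ be the unit singlet vector and $\mathcal Y_s$ its orthogonal complement. Let $R_{s,s'}(\lambda)$ be the fused R-matrices in the homogeneous gradation. For the appropriate coproduct, the Lax matrix $L_s=R_{s,1}$ is

$$L_s(\lambda)=\frac1{[\lambda+i\frac{s+1}2]}\begin{pmatrix}[\lambda+\frac i2+iS^z]&[i]\,e^{-i\eta\lambda}S^-\\ [i]\,e^{i\eta\lambda}S^+&[\lambda+\frac i2-iS^z]\end{pmatrix}.\tag{2.4}$$

We write $P$ for the permutation and $\hat L_s(\lambda)=L_s(-\lambda)^{-1}$. We use three standard facts.

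**(R1)** [19] The $R_{s,s'}$ satisfy the Yang–Baxter equation $R_{12}(\lambda-\mu)R_{13}(\lambda)R_{23}(\mu)=R_{23}(\mu)R_{13}(\lambda)R_{12}(\lambda-\mu)$. Moreover

$$PR_{s,s'}(\lambda)=\sum_jr_j(\lambda)\,\mathsf P_j,\qquad r_{(s+s')/2}=1,\qquad \frac{r_{j-1}}{r_j}=\frac{[ij-\lambda]}{[ij+\lambda]} .$$

Here $\mathsf P_j$ is a constant partial isometry between the spin-$j$ components of $V_s\otimes V_{s'}$ and $V_{s'}\otimes V_s$. It is the orthogonal projection when $s=s'$.

**(R2)** [20] On two auxiliary copies of $V_s$, the product $L^{(1)}_s(u-\frac i2)L^{(2)}_s(u+\frac i2)$ preserves $\mathcal Y_s\otimes V_1$. Its restriction is conjugate to $L_{s+1}(u)L_{s-1}(u)$ by a constant isomorphism $\mathcal Y_s\simeq V_{s+1}\otimes V_{s-1}$ that preserves weights. On the quotient it acts as the scalar $\phi(u)=\pm[u-is/2]/[u+is/2]$.

**(R3)** [21, 22] For every $2\times2$ matrix $b$ there are meromorphic, generically invertible matrices $K_s(\lambda)\in\mathrm{End}\,V_s$ such that $K_1(0)=1$, the matrix $\frac{ic}2K_1'(0)-b$ is scalar, and on $V_s\otimes V_1$

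$$L_s(\lambda-\mu)K_s(\lambda)\hat L_s(\lambda+\mu)K_1(\mu)=K_1(\mu)L_s(\lambda+\mu)K_s(\lambda)\hat L_s(\lambda-\mu).$$

By (R1), $R(\bar\lambda)^\dagger=R(\lambda)^{-1}$, so $R$ is unitary for real $\lambda$. The matrices $L_s^{\pm1}$ are bounded and holomorphic on the strip, and they fix $\uparrow\otimes\uparrow$. Also

$$d_s(\lambda):=-iL_s'L_s^{-1}=a_{s+1}(\lambda)\,\Pi_s ,$$

where $\Pi_s$ is a constant orthogonal projection that annihilates $\uparrow\otimes\uparrow$. By (2.4), reversing the weight bases of both factors turns $L_s$ into $\hat L_s$.

Finally, $L_1(\lambda)P=1-i\lambda h/c+O(\lambda^2)$, where

$$h=\sigma^x\otimes\sigma^x+\sigma^y\otimes\sigma^y+\Delta(\sigma^z\otimes\sigma^z-1)\pm\sinh\eta\,(\sigma^z\otimes1-1\otimes\sigma^z).$$

For an interval of sites $I=\{l,\dots,r\}$ put $H_I=\sum_{n=l}^{r-1}h_{n,n+1}$. Then $\mathsf H_N$ differs from $H_{\{1,\dots,N\}}$ by boundary fields and a constant.

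### 2.2 The charges and their first properties

Define, with $L_{s,n}$ acting on the auxiliary space and the site $n$,

$$M_{s,I}=L_{s,l}\cdots L_{s,r},\qquad \mathcal D_{s,I}=-iM_{s,I}'M_{s,I}^{-1}=\sum_{n\in I}M_{s,<n}\,d_{s,n}\,M_{s,<n}^{-1},$$

$$\mathcal Q_{s,I}(\lambda)=\langle\Omega_s|\,\mathcal D_{s,I}(\lambda)\otimes1\,|\Omega_s\rangle,\qquad \mathcal Q_{0,I}=0 .$$

The *charges* $\mathcal Q_{s,I}(\lambda)$ act on the spins in $I$. They satisfy $\mathcal Q(\bar\lambda)=\mathcal Q(\lambda)^\dagger$, and $0\le\mathcal Q_{s,I}\le|I|a_{s+1}$ on the real axis. Since $L_1(0)=P$, we have $H_I=-c\,\mathcal Q_{1,I}(0)+O(1)$.

Throughout, $O(\cdot)$ and $o(\cdot)$ refer to the operator norm. Constants may depend on $s$ and $\eta$, but not on $I$. Operators on the spins are identified with their tensor products with the identity of an auxiliary space.

**Lemma 2.1.**

I) *Let $\mathbb L(u)$ be a scalar function times a product of Lax matrices with distinct auxiliary spaces and shifted arguments. Put $\mathbb M=\mathbb L_l\cdots\mathbb L_r$. Then*
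$$[H_I,\mathbb M]=-ic\,\big(\mathbb L_l'\,\mathbb M_{>l}-\mathbb M_{<r}\,\mathbb L_r'\big).\tag{2.5}$$

II) *Apply $L_s(u)^{\pm1}$ successively to the auxiliary space and to $2p$ spins that are all up. Up to an error $O(e^{-\gamma p})$, with $\gamma>0$, the auxiliary space ends in the state $\uparrow$ and the last $p$ spins are still up. This is uniform in the initial auxiliary state and in $u$ in compact subsets of $\mathbb R$.*

*Proof.* I) On two neighbouring sites, put $\check r(\xi)=L_1(\xi)P$. The Yang–Baxter equation gives
$$L_{s,1}(\lambda-\xi)L_{s,2}(\lambda)\,\check r(\xi)=\check r(\xi)\,L_{s,1}(\lambda)L_{s,2}(\lambda-\xi).$$
Its derivative at $\xi=0$ is (2.5) for two sites and one Lax matrix. The Leibniz rule extends this to products, and the sum over bonds telescopes.

II) Each step either changes nothing, or raises the auxiliary weight by one and flips the spin. Below the top weight, the first alternative has an amplitude of modulus at most some $\alpha<1$, by (2.4). In $p$ steps there are at most $(p+1)^s$ histories. Those that have not reached the top have amplitude at most $\alpha^{p-s}$. Once the top is reached nothing more happens. ∎

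We also use the Lieb–Robinson bound [23], in the following form. There is a constant $v_0$ such that, for each $t>0$, the Heisenberg evolution of a local operator over times up to $tN$ changes by an exponentially small amount in $N$ if the Hamiltonian is modified at distance more than $v_0tN$ from it. Since $h$ annihilates $\uparrow\otimes\uparrow$, a stretch of up spins therefore stays up, with an exponentially small error, except within $v_0tN$ of its ends.

## 3 Hydrodynamic limit of the charges

### 3.1 Profiles and their flow

A *profile* is a family of measurable functions $X_s(u,x)\ge0$ and $\bar\varrho_s(u,x)$, for $s\ge1$, such that, with $X_0=0$ and convolution in $u$,

$$X_s=\mathsf g*(a_s-\bar\varrho_s),\qquad 0\le\bar\varrho_s\le\tau_s:=a_s-X_{s-1}-X_{s+1}.\tag{3.1}$$

We put $\varrho_s=\tau_s-\bar\varrho_s$. The functions $\varrho_s,\bar\varrho_s,\tau_s$ are $2\pi$ times the densities of $s$-strings, of their holes, and of available states. Convolution with $\mathsf g$ is injective on $L^\infty$, so $X$ determines the profile. The *vacuum* is $X=0$, and *support* always refers to $X$.

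Given a profile on $\mathbb R$, put $\theta^0_s(u;x)=\int_0^x\tau_s$. By (3.1) there is a nondecreasing 1-Lipschitz function $G_s(u,\cdot)$ such that

$$\int_0^x\bar\varrho_s(u,x')\,dx'=G_s\big(u,\theta_s^0(u;x)\big).\tag{3.2}$$

We extend it by constants outside the range of $\theta^0_s$, and set $G_0=0$. For fixed $(x,t)$ consider the following system for functions $\theta_s(u)$:

$$\theta_s=\delta_{s1}\,(xa_*-ct\,a_*')+\mathsf g*\big[G_{s-1}(\theta_{s-1})+G_{s+1}(\theta_{s+1})\big].\tag{3.3}$$

Here $G_s(\theta_s)$ means $u\mapsto G_s(u,\theta_s(u))$. This is the quadrature of [16, 17], written for the present model. By (2.2), $\theta^0$ solves it at $t=0$.

**Lemma 3.1.** *The system (3.3) has exactly one solution $\theta_s(u;x,t)$ that is bounded uniformly in $s$ and $u$. It is Lipschitz in $(x,t)$, and $\tau_s=\partial_x\theta_s$, $\bar\varrho_s=\partial_xG_s(\theta_s)$ define a profile for every $t$. These evolutions form a group. They commute with translations in $x$ and with $(u,x)\mapsto(-u,-x)$, and they propagate with speed at most $\pi c$.*

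*Proof.* We use a maximum principle. Suppose that the functions $D_s$ are uniformly bounded, that $D_0=0$, and that
$$D_s\le\mathsf g*\big((D_{s-1})_++(D_{s+1})_+\big).$$
Then $m_s=\sup(D_s)_+$ satisfies $2m_s\le m_{s-1}+m_{s+1}$. A bounded nonnegative convex sequence with $m_0=0$ vanishes, so $D_s\le0$.

Since $G(z)-G(z')\le(z-z')_+$, bounded solutions depend monotonically on the first term of (3.3). In particular they are unique. By (2.2), $\theta^0(x-\pi c|t|)$ is a subsolution and $\theta^0(x+\pi c|t|)$ is a supersolution. Monotone iteration gives a solution between them.

Monotonicity also gives $\theta(x',t')\ge\theta(x,t)$ whenever $x'-x\ge\pi c|t'-t|$. Applying the maximum principle to $\theta_s(x',t)-\theta_s(x,t)-(x'-x)a_s$, with $x'\ge x$, we obtain
$$0\le\partial_x\theta_s\le a_s,\qquad|\partial_t\theta_s|\le\pi c\,\partial_x\theta_s .$$
Differentiating (3.3) in $x$ now gives (3.1).

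Subtracting from (3.3) its value at a point $(x_0,t_0)$ gives the same system with the origin moved to that point. Uniqueness then gives translation invariance and the group property. It also gives the reflection symmetry. Only the values of $G$ between the two barriers are used, which bounds the speed. ∎

Put $v_s=-\partial_t\theta_s/\partial_x\theta_s$, with $v_s=0$ where $\partial_x\theta_s=0$. The chain rule shows that, in the sense of distributions,

$$\partial_t\varrho_s+\partial_x(v_s\varrho_s)=0,\qquad v_s\tau_s=\delta_{s1}\,c\,a_*'+\mathsf g*\big(v_{s-1}\bar\varrho_{s-1}+v_{s+1}\bar\varrho_{s+1}\big),\tag{3.4}$$

where $\bar\varrho_0=0$. These are the GHD equations of [6, 7, 8], and $v_s$ is the dressed velocity.

### 3.2 The main theorem

For a real interval $B$, we write $NB$ for the set of sites $n$ with $n/N\in B$.

**Theorem 3.2.** *Let $\Delta\ge1$ and $\mathbf b_\pm\in\mathbb R^3$. Let $\omega_N$ be states of $N$ spins. Assume that $N^{-1}\mathcal Q_{s,NB}(\lambda)$ converges in mean square to a number, for every $s\ge1$, every $\lambda\in\mathbb R$ and every interval $B\subset[0,1]$.*

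I) *These numbers equal $\int_BX_s(\lambda,x)\,dx$ for a profile $X$ on $[0,1]$.*

II) *Extend $X$ to $\mathbb R$ by $X_s(\lambda,-x)=X_s(-\lambda,x)$ and $X_s(\lambda,x+2)=X_s(\lambda,x)$. Let $X_s(\lambda,x,t)$ be its evolution under Lemma 3.1. Then for all $t\in\mathbb R$ and all $s,\lambda,B$,*

$$\lim_{N\to\infty}\omega_N\Big(e^{itN\mathsf H_N}\Big(\frac1N\,\mathcal Q_{s,NB}(\lambda)-\int_BX_s(\lambda,x,t)\,dx\Big)^2e^{-itN\mathsf H_N}\Big)=0 .$$

*In particular the macroscopic energy density is $\Delta-c\,X_1(0,x,t)$.*

The proof occupies Sections 4–6.

**Remark.** a) By (5.1) below, the hypothesis holds whenever spatial averages of local operators obey a law of large numbers. Examples are product states with a piecewise continuous Bloch vector, Néel and dimer states, and Gibbs states of different temperatures placed side by side.

b) By the Lieb–Robinson bound and the finite speed in Lemma 3.1, the theorem implies the same statement for the infinite chain, without reflections.

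c) Suppose the initial profile is constant on each side of the origin. Then $G_s(u,\cdot)$ is linear on each half-line and $\theta_s=(x-tv_s)\tau_s$. The filling $\varrho_s/\tau_s$ takes its left or right initial value according as $x/t<v_s$ or $x/t>v_s$, for $t>0$. This is the solution of the bipartite problem predicted in [6, 7, 8].

## 4 String operators and string–charge duality

Fix $s\ge1$, an interval $I$ and a real $u$. On two auxiliary copies of $V_s$ put

$$\mathbb M_y=M^{(1)}_{s,I}(u-iy)\,M^{(2)}_{s,I}(u+iy),\qquad\Gamma_y=PR_{s,s}(2iy),\qquad |y|\le\tfrac12 .$$

For $0\le y\le\frac12$ the Yang–Baxter equation gives $\mathbb M_y\Gamma_y=\Gamma_y\mathbb M_{-y}$. Since $\mathbb M_y^\dagger=\mathbb M_{-y}^{-1}$, we get

$$\mathbb M_y\,\Gamma_y\,\mathbb M_y^\dagger=\Gamma_y .\tag{4.1}$$

We write matrices in blocks for $V_s\otimes V_s=\mathcal Y_s\oplus\mathbb C\Omega_s$, with index 1 for $\mathcal Y_s$ and index 0 for the singlet. By (R1), $\Gamma_y$ is block diagonal and positive for $0\le y<\frac12$. At $y=\frac12$ its $\mathcal Y_s$ block is still positive, while its singlet entry has a simple zero.

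Replace $\mathbb M$ by $C\mathbb MC^{-1}$ and $\Gamma$ by $C\Gamma C^\dagger$, where $C$ is a constant block diagonal matrix that preserves weights. We can then assume that at $y=\frac12$

$$\Gamma=\begin{pmatrix}1&0\\0&0\end{pmatrix},\qquad\partial_y\Gamma=\begin{pmatrix}*&0\\0&-1\end{pmatrix},\qquad\mathbb M=\phi(u)^{|I|}\begin{pmatrix}Y_I(u)&Z_I(u)\\0&1\end{pmatrix}.$$

The last formula follows from (R2) and defines $Y_I$ and $Z_I$. If $I'$ lies immediately to the right of $I$, then

$$Y_{I\cup I'}=Y_IY_{I'},\qquad Z_{I\cup I'}=Z_I+Y_IZ_{I'} .\tag{4.2}$$

Define also

$$\mathcal P_{s,I}=\mathcal Q^+_{s,I}+\mathcal Q^-_{s,I}-\mathcal Q_{s-1,I}-\mathcal Q_{s+1,I},\qquad\mathcal T_{s,I}=|I|a_s-\mathcal Q_{s-1,I}-\mathcal Q_{s+1,I},$$

$$\mathcal E_{I,I'}=\mathcal Q_{s,I\cup I'}-\mathcal Q_{s,I}-\mathcal Q_{s,I'} .$$

**Proposition 4.1.** *The following estimates are uniform in the spectral parameters.*

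I) *$Y_I$ is unitary, $Z_I=O(|I|^{1/2})$ and $\partial_uZ_I=O(|I|^{3/2})$.*

II) *$\mathcal D_{s,I}(\lambda)=\mathcal Q_{s,I}(\lambda)+O(|I|^{1/2})$ on the strip. For real $\lambda,\mu$,*
$$[M_{s',I}(\mu),\mathcal Q_{s,I}(\lambda)]=O(|I|^{1/2}),\qquad\mathcal E_{I,I'}(\lambda)=O(|I'|^{1/2}).$$

III) *We have*
$$\tfrac12Z_I^\dagger Z_I=\mathcal T_{s,I}-\mathcal P_{s,I},\qquad\tfrac12Z_IZ_I^\dagger=\mathcal P_{s,I}+O(|I|^{1/2}),\qquad iY_I'Y_I^{-1}=\mathcal T_{s,I}+O(|I|^{1/2}).$$

IV) *$\tfrac12Z_I(Y_IZ_{I'})^\dagger=\mathcal E^-_{I,I'}+O(|I\cup I'|^{1/2})$.*

*Proof.* We drop the indices $s$ and $I$. Equation (4.1) at $y=\frac12$ shows that $Y$ is unitary, because $|\phi|=1$. Thus $\Theta=iY'Y^{-1}$ is Hermitian. It is $O(|I|)$, since $Y$ is a product of $|I|$ unitaries with bounded derivatives.

Let $\Xi=\partial_y\mathbb M\,\mathbb M^{-1}$ at $y=\frac12$. We have $\partial_y=-2i\partial_1+i\partial_u$, where $\partial_1$ acts on the argument of $M^{(1)}$. Write $\mathcal D^-_{ab}$ for the blocks of $\mathcal D(u-\frac i2)\otimes1$ in the new basis. Since $-i\phi'/\phi=a_s$,

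$$\Xi_{00}=2\mathcal Q^--|I|a_s,\qquad\Xi_{01}=2\mathcal D^-_{01},\qquad\Xi_{11}=2\mathcal D^-_{11}-|I|a_s+\Theta .$$

The derivative of (4.1) is
$$\Xi\,\Gamma+\Gamma\,\Xi^\dagger+\mathbb M\,\partial_y\Gamma\,\mathbb M^\dagger=\partial_y\Gamma .$$
Its blocks $(0,1)$ and $(1,1)$ give

$$Z^\dagger=\Xi_{01}=2\mathcal D^-_{01},\qquad ZZ^\dagger=\Xi_{11}+\Xi_{11}^\dagger+O(1).\tag{4.3}$$

For $y<\frac12$, (4.1) also reads $\mathbb M^\dagger\Gamma^{-1}\mathbb M=\Gamma^{-1}$. The block $(0,0)$ of this equation is
$$\mathbb M_{00}^\dagger\mathbb M_{00}+\Gamma_{00}\,\mathbb M_{10}^\dagger\Gamma_{11}^{-1}\mathbb M_{10}=1 .$$
Differentiate at $y=\frac12$, using $\partial_y\mathbb M_{00}=\phi^{|I|}(\Xi_{00}+Z^\dagger Z)$. The result is

$$Z^\dagger Z=-\Xi_{00}-\Xi_{00}^\dagger=2\big(|I|a_s-\mathcal Q^+-\mathcal Q^-\big).\tag{4.4}$$

This is the first identity of III).

The singlet is a nondegenerate pairing. Hence the map $T\mapsto(T\otimes1)_{01}$ on $\mathrm{End}\,V_s$ has exactly the scalars as its kernel. The first identity of (4.3) therefore gives

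$$\|\mathcal D^--\mathcal Q^-\|\le C\|Z\| .\tag{4.5}$$

Adding (4.4) to the second identity of (4.3), we obtain

$$ZZ^\dagger+Z^\dagger Z=2\Theta+O(\|Z\|+1).\tag{4.6}$$

Both terms on the left are positive, so $\|Z\|^2\le C(|I|+\|Z\|)$. Thus $Z=O(|I|^{1/2})$. Next,
$$Z'=\sum_{n\in I}Y_{<n}\,(Y_n'Z_{>n}+Z_n')=O(|I|^{3/2}).$$
This proves I), for every $s$.

By (4.5) and its adjoint, $\mathcal D-\mathcal Q=O(|I|^{1/2})$ on both boundary lines of the strip. This function is bounded and holomorphic on the strip, so the estimate holds inside as well.

For real $\lambda,\mu$, take the logarithmic derivative in $\lambda$ of
$$R\,M_{s'}(\mu)M_s(\lambda)=M_s(\lambda)M_{s'}(\mu)\,R,\qquad R=R_{s',s}(\mu-\lambda).$$
All factors are unitary, and we find

$$M_{s'}\,\mathcal D_s\,M_{s'}^{-1}=R^{-1}\mathcal D_sR+O(1)=\mathcal Q_s+O(|I|^{1/2}).\tag{4.7}$$

This gives the commutator estimate in II). The estimate on $\mathcal E$ follows from

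$$\mathcal D_{I\cup I'}=\mathcal D_I+M_I\,\mathcal D_{I'}\,M_I^{-1},\tag{4.8}$$

because $\mathcal Q_{I'}$ commutes with $M_I$.

By (R2), $|I|a_s-\Theta$ is conjugate by a constant auxiliary matrix to $\mathcal D_{s+1}+M_{s+1}\mathcal D_{s-1}M_{s+1}^{-1}$. Hence $\Theta=\mathcal T+O(|I|^{1/2})$, by II) and (4.7). Together with (4.4) and (4.6), this completes III).

For IV), take (4.8) at $u-\frac i2$ and tensor it with the identity of the second auxiliary space. There $M_I$ may be replaced by $\mathbb M_I$, since $M^{(2)}_I$ commutes with $\mathcal D_{I'}\otimes1$. The block $(1,1)$ is
$$(\mathcal D^-_{I\cup I'})_{11}=(\mathcal D^-_I)_{11}+Y_I(\mathcal D^-_{I'})_{11}Y_I^\dagger+Z_I(\mathcal D^-_{I'})_{01}Y_I^\dagger .$$
Now use II) and (4.3). ∎

We record two consequences. First, by (2.3) and (4.4),

$$\mathcal Q_{s,I}=\mathsf g*\big(|I|a_s-\tfrac12Z_I^\dagger Z_I\big).\tag{4.9}$$

So $\mathcal Q_{s,I}/|I|$ is Lipschitz on the real axis, uniformly in $I$.

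Second, let $\mathcal C$ be a spatial reflection $I\mapsto\bar I$ combined with the reversal of all spins. Up to the reversal of the auxiliary basis, $\mathcal C$ turns $M_I(\lambda)$ into $M_{\bar I}(-\lambda)^{-1}$. By II), for real $\lambda$,

$$\mathcal C\,\mathcal Q_{s,I}(\lambda)\,\mathcal C^{-1}=\mathcal Q_{s,\bar I}(-\lambda)+O(|I|^{1/2}).\tag{4.10}$$

## 5 Macroscopic observables and the phase-space distribution

### 5.1 The algebra of macroscopic charges

Consider the $C^*$-algebra of bounded sequences of operators indexed by $N$, modulo sequences that tend to zero in norm. For a bounded real interval $A$, let $\mathfrak C(A)$ be the unital $C^*$-subalgebra generated by the sequences $N^{-1}\mathcal Q_{s,NB}(\lambda)$, with $B\subset A$ and $\lambda\in\mathbb R$.

**Proposition 5.1.** *The algebra $\mathfrak C(A)$ is commutative. Each of its characters is given by a profile on $A$, through*

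$$N^{-1}\mathcal Q_{s,NB}(\lambda)\mapsto\int_BX_s(\lambda,x)\,dx,\qquad N^{-1}\!\int f\,\mathcal P_{s,NB}\,du\mapsto\int_B\!\int f\varrho_s\,du\,dx\quad(f\in L^1).$$

*Moreover, $N^{-1}\int f\,\mathcal E^\pm_{NB,NB'}\,du\to0$ for adjacent intervals $B,B'$ and $f\in L^1$.*

*Proof.* Cut $NB$ into blocks of length $\ell$. Proposition 4.1 II) gives

$$N^{-1}\mathcal Q_{s,NB}=N^{-1}\sum_{\text{blocks }I}\mathcal Q_{s,I}+O(\ell^{-1/2}+\ell/N).\tag{5.1}$$

After averaging over the position of the blocks, each generator is therefore a norm limit of spatial averages of local operators. Such averages commute as $N\to\infty$. The generators are also additive in $B$.

If $f$ is a linear combination of Gaussians, a shift of contour gives $\int f\,\mathcal Q^\pm=\int f^\mp\mathcal Q$. For such $f$, the sequence $N^{-1}\int f\,\mathcal P_{s,NB}$ thus lies in $\mathfrak C(A)$ and is additive in $B$, and $N^{-1}\int f\,\mathcal E^\pm\to0$. By Proposition 4.1, $\mathcal P_{s,NB}$ and $\mathcal E^\pm$ are $O(N)$ uniformly in $u$. All these statements therefore extend to $f\in L^1$.

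Let $f\ge0$. By III), the inequalities $0\le N^{-1}\int f\mathcal P\le N^{-1}\int f\mathcal T$ hold in $\mathfrak C(A)$. A character thus defines bounded densities with $0\le\varrho_s\le\tau_s$. The remaining relation in (3.1) follows from (4.9). ∎

This proves Theorem 3.2 I), since under its hypothesis the states converge to a character of $\mathfrak C([0,1])$.

### 5.2 Conserved functionals of the flow

For a profile of compact support, put $Q_s(u;x)=\int_{-\infty}^xX_s(u,x')\,dx'$ and

$$\vartheta_s(u;x,t)=x\,a_s(u)-ct\,a_s'(u)-Q_{s-1}(u;x)-Q_{s+1}(u;x).$$

Here $t$ is only a parameter. For $s\ge1$, $k\in\mathbb R$ and $f$ continuous with compact support, define

$$\mathcal N_t=\mathcal N_t(s,f,k)=\iint f(u)\,e^{ik\vartheta_s(u;x,t)}\varrho_s(u,x)\,dx\,du .\tag{5.2}$$

Approximating the exponential by step functions of $(u,x)$ shows that $\mathcal N_t$, restricted to profiles supported in $A$, is an element of $\mathfrak C(A)$.

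**Lemma 5.2.** *Let $X^0,X^1$ be profiles of compact support, with $\mathcal N_t[X^1]=\mathcal N_0[X^0]$ for all $s,f,k$. Then $X^1$ is the evolution of $X^0$ at time $t$.*

*Proof.* Write $\vartheta^0$ for the functions $\vartheta$ of $X^0$ with parameter $0$, and $\vartheta^1$ for those of $X^1$ with parameter $t$. For almost every $u$, the images of the measures $\varrho^j_s(u,x)\,dx$ under $x\mapsto\vartheta^j_s(u;x)$ have the same Fourier transform for $j=0,1$. So they coincide. Let $\hat R_s(u,\cdot)$ be their distribution function.

Since $\partial_x\vartheta^j_s=\tau^j_s\ge\varrho^j_s\ge0$, the function $\hat R_s$ is 1-Lipschitz, and
$$\int_{-\infty}^x\varrho^j_s=\hat R_s(\vartheta^j_s).$$
Put $\tilde G_s(u,z)=z-\hat R_s(u,z)$. By (3.1), $X_s=\mathsf g*(\varrho_s+X_{s-1}+X_{s+1})$. Integrating in $x$ gives
$$Q^1_s=\mathsf g*\big(xa_s-ct\,a_s'-\tilde G_s(\vartheta^1_s)\big),$$
and the same formula for $Q^0_s$ with $t=0$.

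By (2.2), $\vartheta^0$ and $\vartheta^1$ are therefore bounded solutions of (3.3) with $\tilde G$ in place of $G$, at times $0$ and $t$. Subtracting the value of $\vartheta^0$ at $x=0$ turns $\tilde G$ into the function $G$ of $X^0$. The uniqueness in Lemma 3.1 concludes the proof. ∎

### 5.3 The Wigner function of the string operators

**Proposition 5.3.** *Let $A=[-\kappa,\kappa]$ and $Z=Z_{NA}$. In operator norm,*

$$\frac1{2N}\int f(u)\,e^{-ik\kappa a_s(u)}\,Z(u)\,Z(u+k/N)^\dagger\,du=\mathcal N_0(s,f,k)+o(1),$$

*where the right side acts as the identity on $\mathcal Y_s$.*

*Proof.* Cut $A$ into intervals of length $\epsilon$. Let $I_j$ be the corresponding sets of sites, and $I_{<j}$, $I_{>j}$ the unions of those to the left and to the right of $I_j$. By (4.2),
$$Z=\sum_j\hat Z_j,\qquad\hat Z_j=Y_{I_{<j}}Z_{I_j}.$$

Put $T_j(u)=N^{-1}\mathcal T_{s,I_{<j}}(u)$. By (4.9) this is Lipschitz in $u$, uniformly in $N$. The differential equation for $Y$ in Proposition 4.1 III) gives
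$$Y_{I_{<j}}(u+k/N)=e^{-ikT_j(u)}\,Y_{I_{<j}}(u)+o(1).$$
By Proposition 4.1 I),
$$Z_{I_j}(u+k/N)-Z_{I_j}(u)=O(\epsilon^{3/2}N^{1/2}).$$
There are $O(1/\epsilon)$ intervals. Hence, uniformly in $u$,

$$Z(u+k/N)^\dagger=\sum_j\hat Z_j(u)^\dagger e^{ikT_j(u)}+O(\sqrt{\epsilon N})+o(\sqrt N).\tag{5.3}$$

Now write $Z=Z_{I_{<j}}+Y_{I_{<j}}\big(Z_{I_j}+Y_{I_j}Z_{I_{>j}}\big)$. Apply Proposition 4.1 III), IV) and the adjoint of IV). Operators on the spins in $I_j\cup I_{>j}$ commute with $Y_{I_{<j}}$, so

$$\tfrac12\,Z\hat Z_j^\dagger=\mathcal E^-_{I_{<j},I_j}+\mathcal P_{s,I_j}+\mathcal E^+_{I_j,I_{>j}}+O(\sqrt N).\tag{5.4}$$

Multiply (5.3) on the left by $Z(u)/2N$, insert (5.4), and integrate in $u$. The functions $e^{ikT_j(u)}$ can be approximated in norm by step functions, uniformly in $N$. The terms $\mathcal E^\pm$ thus disappear in the limit, by Proposition 5.1.

On a profile, $T_j$ takes the value $\vartheta_s(u;x_j,0)+\kappa a_s(u)$, where $x_j$ is the left end of the $j$-th interval. What remains is therefore a Riemann sum for (5.2), with error $O(\epsilon)$. The total error is $O(\sqrt\epsilon)+o(1)$, and $\epsilon$ is arbitrary. ∎

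## 6 Time evolution

Fix a free ultrafilter on the integers $N$. For a bounded real interval $A$, consider bounded sequences of vectors $\psi_N$ of the infinite chain in which all spins outside $NA$ are up. Define their scalar product as the limit along the ultrafilter, and divide by the null vectors. Call the resulting space $\mathscr H(A)$, and put $\mathscr H=\bigcup_A\mathscr H(A)$. Mixed states are included by tensoring with a purifying space, which affects no operator norm estimate.

The algebra $\mathfrak C(A)$ acts on $\mathscr H(A)$. The charges of intervals outside $A$ act there as zero, by Proposition 4.1 II), since $\mathcal D$ annihilates the vector with all spins and the auxiliary space up. Functions of compactly supported profiles, such as $Q_s(u;x)$ and $\mathcal N_t$, therefore act on $\mathscr H$ and preserve every $\mathscr H(A)$. We say that a unit vector *has profile $X$* if it is a joint eigenvector with the corresponding character.

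By the Lieb–Robinson bound, the sequence $e^{-itNH_I}$ defines a unitary group $U(t)$ on $\mathscr H$. Here $I=N[-\kappa,\kappa]$, and the action on a given vector does not depend on $\kappa$ once $\kappa$ is large.

### 6.1 Evolution in the bulk

**Proposition 6.1.** *On $\mathscr H$ we have $U(t)^\dagger\,\mathcal N_{t_1+t}\,U(t)=\mathcal N_{t_1}$.*

*Proof.* Let $\psi,\psi'\in\mathscr H$. Choose $\kappa$ so large that, during the whole evolution, at least $N$ spins at each end of $I=\{l,\dots,r\}$ stay up, with an exponentially small error. Let $\mathsf e$ be the unit top vector of $\mathcal Y_s$, and put
$$\mathcal A(u)\psi=Z_I(u)^\dagger(\mathsf e\otimes\psi).$$

Apply (2.5) to $\phi^{-|I|}\mathbb M_{1/2}$ and take the adjoint of the block $(1,0)$:

$$Z_I^\dagger H_I-H_IZ_I^\dagger=ic\,\big(Z_{>l}^\dagger\,Y_l'^\dagger+Z_l'^\dagger\big)-ic\,Z_r'^\dagger\,Y_{<r}^\dagger .\tag{6.1}$$

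By conservation of weight, the one-site operators $Z_n^\dagger$ and $Z_n'^\dagger$ annihilate $\mathsf e\otimes\uparrow$. Also $Y_n^\dagger(\mathsf e\otimes\uparrow)=\phi\,\mathsf e\otimes\uparrow$, and $\phi'=ia_s\phi$. On $\mathsf e\otimes\psi$, with the spin at $l$ up, the first term on the right of (6.1) thus equals $-c\,a_s(u)\mathcal A(u)\psi$.

The second term is exponentially small, uniformly for $u$ in compact sets. Indeed, by (R2), $Y_{<r}^\dagger$ is conjugate, up to a phase, to the passage of $V_{s+1}$ and then of $V_{s-1}$ from left to right. Lemma 2.1 II), applied to each passage, shows that the auxiliary space arrives at the site $r$ in the state $\mathsf e$. The spin at $r$ is up, so $Z_r'^\dagger$ annihilates the result.

Duhamel's formula now gives
$$\mathcal A(u)\,e^{-itNH_I}\psi=e^{itNc\,a_s(u)}\,e^{-itNH_I}\mathcal A(u)\psi+o(1).$$
Hence the evolution multiplies
$$N^{-1}\langle\mathcal A(u)\psi',\mathcal A(u+k/N)\psi\rangle$$
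by $e^{iktc\,a_s'(u)}$, up to $o(1)$. By Proposition 5.3,
$$\langle U(t)\psi',\mathcal N_0(s,f,k)\,U(t)\psi\rangle=\langle\psi',\mathcal N_0(s,fe^{iktca_s'},k)\,\psi\rangle .$$
Since $\mathcal N_t(s,f,k)=\mathcal N_0(s,fe^{-iktca_s'},k)$, this is the claim as an identity of sesquilinear forms. All the operators preserve $\mathscr H$, so it is an operator identity. ∎

### 6.2 Evolution at a non-diagonal boundary

Let $\mathscr H^-$ be the union of the spaces $\mathscr H(A)$ with $A\subset(-\infty,0]$. On $\mathscr H^-$, let $U_b(t)$ be the evolution generated in the same way by
$$H^b=H_{\{l,\dots,0\}}+b_0 ,$$
where $b_0$ is an arbitrary Hermitian matrix $b$ acting on the site $0$. Define the even total charges
$$Q^{\rm ev}_s(\lambda)=Q_s(\lambda;\infty)+Q_s(-\lambda;\infty).$$

**Lemma 6.2.** *The operators $Q^{\rm ev}_s(\lambda)$ commute with $U_b(t)$ on $\mathscr H^-$ and with $U(t)$ on $\mathscr H$.*

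*Proof.* By continuity we may assume that $K_s(\lambda)$ is finite and invertible. Consider the double-row monodromy matrix
$$\mathcal U(\lambda)=M(\lambda)K_s(\lambda)M(-\lambda)^{-1}$$
on the sites $\{l,\dots,0\}$. Both $\mathcal U$ and its inverse are $O(1)$. Put $\mathcal D^{\mathcal U}=-i\,\mathcal U'\mathcal U^{-1}$. Proposition 4.1 II) gives

$$\mathcal D^{\mathcal U}=\mathcal D(\lambda)+\mathcal U\,\mathcal D(-\lambda)\,\mathcal U^{-1}+O(1)=\mathcal Q(\lambda)+\mathcal Q(-\lambda)+O(\sqrt N).$$

The derivative of (R3) at $\mu=0$ is
$$[b,LK\hat L]=-ic\,(L'K\hat L-LK\hat L').$$
It cancels the terms at the site $0$ produced by (2.5) for $M(\lambda)$ and for $M(-\lambda)^{-1}$. What remains is
$$[H^b,\mathcal U]=c\,d_l(\lambda)\,\mathcal U-c\,\mathcal U\,d_l(-\lambda).$$
Differentiating in $\lambda$, we get

$$[H^b,\mathcal D^{\mathcal U}]=c\,[d_l(\lambda),\mathcal D^{\mathcal U}]-ic\,d_l'(\lambda)-ic\,\mathcal U\,d_l'(-\lambda)\,\mathcal U^{-1}.$$

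Evaluate this between vectors in which the auxiliary space and the $N$ leftmost spins are up. The first two terms vanish, since $d$ and $d'$ are multiples of $\Pi_s$.

In the last term, $\mathcal U^{-1}$ first moves the auxiliary space to the right through these $N$ spins and leaves them up. It then moves it back through them. By Lemma 2.1 II), the auxiliary space and the spin at $l$ end in $\uparrow\otimes\uparrow$, up to an exponentially small error. So this term is exponentially small.

For $l$ far enough to the left, the evolved vectors have the required form at all intermediate times, again up to exponentially small errors. Integration in time proves the first claim. For the second, take $b=0$ and place the boundary far to the right. ∎

For a profile $X$ supported in $x\le0$, let $\tilde X$ be its extension by $\tilde X_s(\lambda,x)=X_s(-\lambda,-x)$ for $x>0$.

**Proposition 6.3.** *If $\psi\in\mathscr H^-$ has profile $X$, then $U_b(t)\psi$ has a profile. It is the restriction to $x\le0$ of the evolution of $\tilde X$ at time $t$.*

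*Proof.* Put $\Sigma_s=-Q^{\rm ev}_{s-1}-Q^{\rm ev}_{s+1}$. For any profile of compact support define

$$\tilde{\mathcal N}_t=\iint f(u)\Big[e^{ik\vartheta_s(u;x,t)}\varrho_s(u,x)+e^{ik(\Sigma_s(u)-\vartheta_s(-u;x,t))}\varrho_s(-u,x)\Big]dx\,du .$$

If the support lies in $x\le0$, then $\tilde{\mathcal N}_t[X]=\mathcal N_t[\tilde X]$, because $a_s$ is even and $a_s'$ is odd. Approximating $e^{ik\Sigma_s(u)}$ with a partition of unity in $u$, and using Proposition 6.1 and Lemma 6.2, we get

$$U(\delta)^\dagger\,\tilde{\mathcal N}_{t+\delta}\,U(\delta)=\tilde{\mathcal N}_t .\tag{6.2}$$

We show that the same identity holds for $U_b$.

Let $x_0=-2v_0|\delta|$, and consider profiles supported in $x\le|x_0|$. On the layer $|x|\le|x_0|$, both exponentials in $\tilde{\mathcal N}_t$ equal $e^{ik\vartheta_s(u;x_0,t)}+O(\delta)$. The densities integrated over this layer are $O(\delta)$. Replace both exponentials on the layer by $e^{ik\vartheta_s(u;x_0,t)}$, and call the resulting functional $\mathcal G_t$. Then
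$$\tilde{\mathcal N}_t=\mathcal G_t+O(\delta^2),$$
with a constant depending only on $s,f,k$ and the model.

The layer enters $\mathcal G_t$ only through $\Sigma_s$ and the integral of $\varrho_s(u,x)+\varrho_s(-u,x)$. This integral is the even total minus the contribution of $x\le x_0$. By the contour shift used in Proposition 5.1, the even total is a linear function of $Q^{\rm ev}$. Thus, on profiles with a fixed bounded support, $\mathcal G_t$ is a uniform limit of polynomials in $Q^{\rm ev}$ and in the charges located in $x\le x_0$.

On $\mathscr H^-$, each of these generators has the same Heisenberg evolution under $U(\delta)$ and under $U_b(\delta)$. For $Q^{\rm ev}$ this is Lemma 6.2. For the others it follows from (5.1) and the Lieb–Robinson bound. The evolved generators preserve $\mathscr H^-$, so the two evolutions of $\mathcal G_{t+\delta}$ also agree there.

Both evolutions map $\mathscr H^-$ to vectors supported in $x\le|x_0|$. With (6.2), we conclude that on $\mathscr H^-$
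$$\big\|U_b(\delta)^\dagger\,\tilde{\mathcal N}_{t+\delta}\,U_b(\delta)-\tilde{\mathcal N}_t\big\|\le C\delta^2 .$$
Summing over $m$ steps of size $\delta=t/m$ and letting $m\to\infty$ gives
$$U_b(t)^\dagger\,\tilde{\mathcal N}_t\,U_b(t)=\tilde{\mathcal N}_0 .$$

So $U_b(t)\psi$ is an eigenvector of every $\tilde{\mathcal N}_t$, with eigenvalue $\mathcal N_0[\tilde X]$. It lies in some $\mathscr H(A)$, and its spectral measure for $\mathfrak C(A)$ is a probability measure on profiles. By continuity, countably many triples $(s,f,k)$ determine all the $\mathcal N_t$. Almost every profile $X^1$ for this measure therefore satisfies $\mathcal N_t[\tilde X^1]=\mathcal N_0[\tilde X]$ for all $s,f,k$. By Lemma 5.2, the measure is concentrated on the stated profile. ∎

### 6.3 Proof of Theorem 3.2 II)

Choose $t_0>0$ with $t_0\max(v_0,\pi c)\le\frac18$, and let $|t|\le t_0$.

Consider first intervals $B\subset[\frac12,1]$. By (5.1) and the Lieb–Robinson bound, we may replace the initial state on $x<\frac14$ by up spins and extend the chain indefinitely to the left. After a translation and a purification, we are in the situation of Proposition 6.3.

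The initial profile used there agrees with the extension in Theorem 3.2 on $[\frac14,\frac74]$. By the finite speed in Lemma 3.1, the two evolved profiles agree on $[\frac12,1]$. The ultrafilter was arbitrary, so the claimed limit holds for such $B$.

For $B\subset[0,\frac12]$ apply the transformation $\mathcal C$. It maps (2.1) to a Hamiltonian of the same form. By (4.10) it maps the profile to $X_s(-\lambda,1-x)$, and this map commutes with the flow. General intervals follow by additivity.

The states at time $\pm t_0$ therefore satisfy the hypothesis of the theorem. The flow preserves the reflection symmetry and the periodicity of the extended profile, and it has the group property. Iterating the argument gives all $t\in\mathbb R$. ∎

## 7 Conclusion and outlook

We have derived generalized hydrodynamics from the Schrödinger equation of the XXZ chain with $\Delta\ge1$. The result holds for every sequence of initial states whose charges have a deterministic profile. General non-diagonal boundary fields enter only through the conservation of the even charges, so the limit does not depend on them. The proof does not diagonalize the transfer matrix. The positivity of the string and hole densities, usually obtained from the string hypothesis, comes here from the operators $ZZ^\dagger$ and $Z^\dagger Z$.

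The theorem has three limitations.

- It concerns the charges $\mathcal Q_s(\lambda)$. It does not show that the local state approaches a generalized Gibbs ensemble.
- It does not determine the transport of the magnetization vector, whose sign or direction is invisible to these charges, as (4.10) and [8] indicate.
- It does not cover $|\Delta|<1$, where the auxiliary representations are no longer all unitary.

The determinant representations initiated in [1] may help with the first point, since they give access to observables that are not conserved.
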